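\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\bg}{\mathbf g}
\newcommand{\br}{\mathbf r}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\FG}{F_{\mathrm{GOE}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Disc}{\operatorname{Disc}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[GOE spacings for graphs of bounded degree]{GOE spacings for regular
graphs, bipartite graphs and random lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

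\begin{abstract}
We prove that the level spacing distribution of a single large random
graph converges to that of the Gaussian Orthogonal Ensemble, for a wide
class of models of bounded degree. The class contains $k$-regular graphs,
for which this was conjectured by Jakobson, Miller, Rivin and Rudnick. It
also contains bipartite regular and biregular graphs, and random lifts of
every finite connected leafless graph other than a cycle.
\end{abstract}
\maketitle

\section{Introduction}

A graph $\cG$ on $N$ vertices carries an adjacency operator
$Af(v)=\sum_{u\sim v}f(u)$, with eigenvalues
$\lambda_1\le\dots\le\lambda_N$. Along a sequence of graphs that look
locally like a fixed tree, the eigenvalues acquire a limiting distribution
$\nu$. The unfolded levels $\hat\lambda_j=N\nu((-\infty,\lambda_j])$ are
then one unit apart on average. The spacing distribution of $\cG$ in an
interval $I$ is
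\[
F_{\cG,I}(\sigma)=
\frac{\#\{j:\lambda_j,\lambda_{j+1}\in I,\
\hat\lambda_{j+1}-\hat\lambda_j\le\sigma\}}
{\#\{j:\lambda_j,\lambda_{j+1}\in I\}} .
\]
We compare it with the spacing law $\FG$ of the Gaussian Orthogonal
Ensemble (GOE) by means of the \emph{discrepancy}
$\Disc(\cG,I)=\sup_\sigma|F_{\cG,I}(\sigma)-\FG(\sigma)|$.

The comparison comes from quantum chaos, where Bohigas, Giannoni and Schmit
\cite{BGS} predicted GOE spacings for an individual chaotic system with
time reversal symmetry. Jakobson, Miller, Rivin and Rudnick \cite{JMRR}
tested this numerically on graphs. They conjectured that, for fixed
$k\ge3$, the discrepancy tends to zero for almost all $k$-regular graphs.
They reported similar numerics for bipartite regular graphs.

Local GOE statistics were proved for polynomially growing degree in
\cite{BHKY}, and for polylogarithmic degree by Bourgade and Huang
\cite{BH}. For fixed $k$, OpenAI \cite{OA} and He, Huang and Wang
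\cite{HHW} recently proved that the eigenvalues of a uniform $k$-regular
graph near a fixed bulk energy converge to the GOE limit process. The paper
\cite{HHW} also finds the law of a gap with a given index, and \cite{OA2}
allows a weak random potential. All three papers concern the uniform
regular ensemble, in which bipartite graphs and lifts have vanishing
probability. For random lifts, Huang and Xu \cite{HX} proved a local law
down to the scale $(\log N)^C/N$, when the base is simple and has degrees
at least $3$. Dembo and McKenzie \cite{DM} studied the eigenvectors of
lifts and of biregular graphs. We know of no earlier proof of GOE
statistics, at fixed degree, for bipartite regular graphs or for lifts of a
general base graph.

We prove that $\Disc(\cG,I)\to0$ in probability for
\begin{enumerate}
\item $k$-regular graphs and bipartite $k$-regular graphs, $k\ge3$;
\item bipartite $(k,l)$-biregular graphs, $k\ge3$, $l\ge2$;
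\item random lifts of any finite connected multigraph that has no leaves
and is not a cycle.
\end{enumerate}
Here $I$ is any closed interval that has positive $\nu$-measure and
contains no atom of $\nu$. In (1) it may be the whole line. The adjacency
operator may be replaced by the Laplacian. These are special cases of
Theorem \ref{main}. For ordinary regular graphs the conclusion could also
be reached by applying our last step, an ergodicity argument, to the
theorem of \cite{OA,HHW}. The other cases need the whole proof.

The route to the GOE is the one found in \cite{HHW}: Gaussian eigenvectors
and invariance under switching give loop equations, and these determine the
limit by \cite{BH}. We obtain the inputs differently. A spacing
distribution is an average over the energy, and at a random energy every
Green function of every graph is bounded in probability. This leads to a
short proof of a weak local law on all scales $\eta\gg1/N$. Because that
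law reaches the scale of the spacings, only boundedly many eigenvectors
matter at a time, and a qualitative description of them suffices. We use no
earlier local law and no quantitative eigenvector estimate.

Sections \ref{sec:trees} and \ref{sec:rmt} give the background on trees and
on random matrices. Section \ref{sec:model} defines the random graphs and
states the theorems. Section \ref{sec:green} treats Green functions,
Section \ref{sec:vec} eigenvectors, and Section \ref{sec:spacings} the
spacings.

\section{Graphs, trees and their spectra}\label{sec:trees}

A \emph{pattern} is a finite connected multigraph with weights. Its
vertices $a$ are called \emph{classes} and its oriented edges $\tau$ are
called \emph{types}. A type has an origin $o(\tau)$ and a reversal
$\bar\tau$, and a loop may be its own reversal. The weights are positive
integers $d_\tau$, real numbers $W_a$, and positive numbers $p_a$ of sum
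$1$, such that $p_\tau:=p_{o(\tau)}d_\tau=p_{\bar\tau}$. We put
$d_a=\sum_{o(\tau)=a}d_\tau$ and always assume
\begin{equation}\label{deg}
\min_a d_a\ge2,\qquad \max_a d_a\ge3 .
\end{equation}

A graph on $N$ vertices with this pattern has $p_aN$ vertices of class $a$.
Each of them carries $d_\tau$ half-edges of every type $\tau$ with origin
$a$. An edge joins a half-edge $h$ of type $\tau$ to a half-edge $\bar h$
of type $\bar\tau$. We write $v_h$ for the vertex of $h$. Our operator is
\[
H=A+W,
\]
where $W$ is multiplication by $W_a$ on class $a$ and a loop counts twice
in $A$. From now on the $\lambda_j$ are the eigenvalues of $H$. The choice
$W_a=-d_a$ gives the Laplacian up to sign.

One class and one type, with $d_\tau=k$, give $k$-regular graphs. Two
classes joined by one edge, with $d_\tau=k$ and $d_{\bar\tau}=l$, give
bipartite $(k,l)$-biregular graphs. Taking all $d_\tau=1$ gives the lifts
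of a base graph.

Let $\cT$ be the infinite tree with the given pattern, and let
$z=E+i\eta$ with $\eta>0$. Let $m_a(z)$ be the diagonal entry of
$(H-z)^{-1}$ on $\cT$ at a vertex of class $a$, and $\nu_a$ the
corresponding spectral measure. Put $m=\sum p_am_a$ and
$\nu=\sum p_a\nu_a$. Let $\gamma_\tau(z)$ be the diagonal entry at $v_h$
after the edge of a half-edge $h$ of type $\tau$ is deleted. Schur's
formula gives, for $a=o(\tau)$,
\begin{equation}\label{rec}
\frac1{\gamma_\tau}=\frac1{m_a}+\gamma_{\bar\tau}
=W_a-z-\sum_{\tau'}B_{\tau\tau'}\gamma_{\tau'} .
\end{equation}
Here $B_{\tau\tau'}=d_{\bar\tau'}-1_{\{\bar\tau'=\tau\}}$ if
$o(\bar\tau')=a$, and $B_{\tau\tau'}=0$ otherwise. Hence
\begin{equation}\label{imrec}
\Im\gamma_\tau=|\gamma_\tau|^2
\Big(\eta+\sum_{\tau'}B_{\tau\tau'}\Im\gamma_{\tau'}\Big).
\end{equation}

The matrix $B$ is irreducible. Indeed, the stochastic matrix
$B_{\tau\tau'}/(d_{o(\tau)}-1)$ preserves the positive measure $(p_\tau)$,
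so it has no transient states. Thus $\tau$ and $\bar\tau'$ communicate
whenever $\tau,\tau'$ are the types of two distinct half-edges at a vertex.
At a vertex of degree at least $3$, all the types and their reversals
therefore communicate. This property passes from each vertex to its
neighbors.

Call a vertex of degree at least $3$ a \emph{branch vertex}. A \emph{chain}
is a path in $\cT$ between two branch vertices whose interior vertices, if
any, have degree $2$. By irreducibility there is $L_0$ such that any $L_0$
consecutive vertices of a path include two branch vertices.

The functions $m_a,\gamma_\tau$ are algebraic \cite{ABS}. So outside a
finite set they continue analytically across $\R$ and do not vanish, and
$\nu$ consists of finitely many atoms and a density $\rho=\Im m/\pi$. We
call a real $E$ outside that finite set \emph{regular} if the following
hold.
\begin{itemize}
\item[(R1)] $\rho(E)>0$. By \eqref{rec}, \eqref{imrec} and irreducibility,
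all $\Im\gamma_\tau(E)$ are then positive.
\item[(R2)] $\Id-\diag(\gamma_\tau(E)^2)B$ is invertible.
\item[(R3)] $E$ is not an eigenvalue of $H$ acting on functions of the
class alone, nor of the restriction of $H$ to the interior of a chain.
\item[(R4)] None of the coefficients in \eqref{chain} below vanishes.
\end{itemize}
By (R3), a solution of $H\xi=E\xi$ along a chain is determined by its two
end values, and these are arbitrary. So if the chains from a branch vertex
$v_0$ end at $v_1,\dots,v_d$, the equation at $v_0$ becomes
\begin{equation}\label{chain}
\sum_{i=0}^d\alpha_i(E)\,\xi(v_i)=0 .
\end{equation}
The $\alpha_i$ are nonzero rational functions: $\alpha_0\sim-E$ at
infinity, and for $i\ge1$, $\pm1/\alpha_i$ is the characteristic polynomial
of the interior of the $i$th chain. The determinant in (R2) is algebraic
and tends to $1$ at infinity. Hence the regular energies form an open set
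that omits only finitely many points of $\{\rho>0\}$.

The \emph{star} of a vertex of class $a$ consists of that vertex, numbered
$0$, and its neighbors $1,\dots,d$, reached by half-edges of types
$\tau_1,\dots,\tau_d$. The Green function of $\cT$ on a star is
$\bg_a=\mathsf M^{-1}$, where the nonzero entries of $\mathsf M$ are
$\mathsf M_{00}=W_a-z$, $\mathsf M_{0i}=\mathsf M_{i0}=1$ and
$\mathsf M_{ii}=1/\gamma_{\bar\tau_i}$. On an edge it is
\begin{equation}\label{edge}
\bg_\tau=\begin{pmatrix}1/\gamma_\tau&1\\1&1/\gamma_{\bar\tau}
\end{pmatrix}^{-1}.
\end{equation}
For regular $E$, the \emph{Gaussian wave} $Z$ is the family of centered
real Gaussian vectors $Z_a,Z_\tau$ with covariances $\Im\bg_a(E)$ and
$\Im\bg_\tau(E)$. Put
\[
r(\xi)=(W_a-E)\xi_0+\sum_{i=1}^d\xi_i,\qquad
\ell_\tau(\xi_0,\xi_1)=
\frac{\xi_1+\gamma_{\bar\tau}\xi_0}{\sqrt{\Im\gamma_{\bar\tau}}} .
\]
For a family $Y$ of star variables $Y_a$ satisfying $r(Y_a)=0$, with edge
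marginals $Y_\tau$, define
\[
\Psi(Y)=\sum_ap_a\Ent(Y_a)-\frac12\sum_\tau p_\tau\Ent(Y_\tau).
\]
Here $\Ent$ is differential entropy, computed on a star in the coordinates
$\xi_0,\dots,\xi_{d-1}$. Since $\sum p_ad_a=\sum p_\tau$, the functional
$\Psi$ is invariant under dilations. Finally let
$\cL(z)=-\int\log|x-z|\,d\nu(x)$.

\begin{lemma}\label{wave}
The vector $Z_a$ is supported and nondegenerate on $\{r=0\}$, and $Z_\tau$
is nondegenerate. Their inverse covariance forms are
\[
\sum_{i=1}^d|\ell_{\tau_i}(\xi_0,\xi_i)|^2\qquad\text{and}\qquad
|\ell_\tau(\xi_0,\xi_1)|^2+|\ell_{\bar\tau}(\xi_1,\xi_0)|^2 .
\]
Moreover $\Psi(Z)=\cL(E+i0)$.
\end{lemma}

\begin{proof}
The matrix $\mathsf M(\Im\mathsf M^{-1})\mathsf M^*=-\Im\mathsf M$ is
diagonal, with entries $0$ and
$\Im\gamma_{\bar\tau_i}/|\gamma_{\bar\tau_i}|^2$. So $r(Z_a)=0$, and the
$d$ complex forms $\ell_{\tau_i}$ evaluated at $Z_a$ are orthonormal in
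$L^2$. This gives the assertions on $Z_a$, and the edge is treated in the
same way. As $\det\mathsf M=m_a^{-1}\prod\gamma_{\bar\tau_i}^{-1}$, taking
determinants gives
\begin{align*}
\Ent(Z_a)&=\tfrac d2\log2\pi e+\log|m_a|
+\tfrac12\textstyle\sum_i\log\Im\gamma_{\bar\tau_i},\\
\Ent(Z_\tau)&=\log2\pi e-\log|1-\gamma_\tau\gamma_{\bar\tau}|
+\tfrac12\log(\Im\gamma_\tau\Im\gamma_{\bar\tau}).
\end{align*}
Thus $\Psi(Z)$ is the real part, at $z=E$, of
\[
\sum_ap_a\log m_a+\frac12\sum_\tau p_\tau
\log(1-\gamma_\tau\gamma_{\bar\tau}).
\]
By \eqref{rec} we have
$(\log m_a)'=m_a(1+\sum_{o(\tau)=a}d_\tau\gamma_{\bar\tau}')$ and
$m_{o(\tau)}=\gamma_\tau/(1-\gamma_\tau\gamma_{\bar\tau})$. So the
displayed function has derivative $m$. Comparing at infinity, its real part
is $\cL(z)$. (This last identity is the Floquet formula of \cite{BBGSS}.)
\end{proof}

\section{The GOE limit}\label{sec:rmt}

The unfolded bulk eigenvalues of the GOE converge to a stationary simple
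point process of intensity $1$, called $\Sine$. The Gaudin--Mehta law
$\FG(\sigma)$ is the expected number of its points in $[0,1)$ whose
successor is within distance $\sigma$. It is a continuous distribution
function.

The correlation functions of $\Sine$ are Pfaffians of a bounded
translation-invariant kernel that vanishes at infinity \cite{Mehta}. They
therefore factorize when two groups of points move apart. The $n$th one is
at most $C^nn^{n/2}$ by Hadamard's inequality, so Laplace functionals
factorize as well. Thus $\Sine$ is mixing, and in particular ergodic.

A holomorphic function $s$ on the upper half-plane with $\Im s\ge0$ is
called \emph{particle-generated} if
\begin{equation}\label{nev}
s(\zeta)=b+c\zeta+\sum_j\Big(\frac1{x_j-\zeta}-\frac{x_j}{1+x_j^2}\Big)
\end{equation}
with $b,x_j$ real, $c\ge0$ and $\sum(1+x_j^2)^{-1}<\infty$. We set
$s(\bar\zeta)=\overline{s(\zeta)}$. We shall use the case $\beta=1$ of
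\cite[Theorem 1.5]{BH}.

\begin{theorem}[Bourgade--Huang]\label{BH}
Let $s$ be a random particle-generated function whose values have finite
moments of all orders. Suppose that for all $p\ge0$ and all nonreal
$\zeta,\zeta_1,\dots,\zeta_p$,
\begin{equation}\label{loop}
\E\Big[\big(s(\zeta)^2+s'(\zeta)+1\big)f
+2\sum_{j=1}^p\frac{\partial f}{\partial s(\zeta_j)}\,
\partial_{\zeta_j}\frac{s(\zeta)-s(\zeta_j)}{\zeta-\zeta_j}\Big]=0
\end{equation}
with $f=\prod_{j=1}^ps(\zeta_j)$. Then $\{x_j/\pi\}$ has the law of
$\Sine$.
\end{theorem}

\section{Random graphs with a given pattern}\label{sec:model}

Let $N\to\infty$ through values for which graphs with the pattern exist.
The random graph $\cG_N$ is obtained by matching the half-edges of type
$\tau$ to those of type $\bar\tau$ uniformly at random, independently for
the different pairs $\{\tau,\bar\tau\}$. When $\tau=\bar\tau$ we take a
uniform perfect matching.

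Exposing the matching edge by edge shows that the ball of any fixed radius
about a given vertex contains a cycle with probability $O(1/N)$. By
polynomial approximation, the spectral measure averaged over class $a$
converges to $\nu_a$ in probability.

\begin{theorem}\label{main}
Fix a pattern satisfying \eqref{deg}. Let $I$ be a closed interval,
possibly unbounded, with $\nu(I)>0$ and containing no atom of $\nu$. Then
$\Disc(\cG_N,I)\to0$ in probability.
\end{theorem}

In the regular and biregular cases, $\cG_N$ is simple with probability
bounded away from zero, and is uniform when conditioned to be simple
\cite{BBK,Wor}. So the theorem holds for uniform simple graphs too. For
$k$-regular graphs, bipartite or not, $\nu$ is the Kesten--McKay law, which
has no atoms.

The theorem will be deduced from the following one. In the rest of the
paper, $J$ is a compact interval of regular energies with positive length.

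\begin{theorem}\label{sine}
Let $E$ be uniform on $J$ and independent of $\cG_N$. Then $E$ and the
point process $\{N\rho(E)(\lambda_j-E)\}$ converge jointly in law to $E$
and an independent copy of $\Sine$.
\end{theorem}

\section{Green functions}\label{sec:green}

Let $E$ be uniform on $J$ and independent of all other random choices. Let
$z=E+i\eta$, where $\eta\in[1/N,\eta_0]$ is deterministic. We fix $\eta_0$
so small that the $\gamma_\tau$, the $1/\Im\gamma_\tau$ and the inverse in
(R2) are bounded for $E\in J$ and $0\le\eta\le\eta_0$. Constants $c,C>0$ do
not depend on $N$ or $\eta$.

Call a random variable $X$ \emph{tame} if $\Pr(|X|>M)\le CM^{-c}$ for all
$M>0$, and \emph{small} if $\E\min(1,|X|)\le C(N\eta)^{-c}$. The product of
a tame and a small variable is small. Events of probability $O(1/N)$ do not
affect smallness.

For a finite signed measure $\theta$ and $\eta\ge0$, Kolmogorov's weak-type
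inequality states that
\begin{equation}\label{weak}
\Big|\Big\{E:\Big|\int\frac{d\theta(x)}{x-E-i\eta}\Big|>M\Big\}\Big|
\le\frac{C\|\theta\|}M .
\end{equation}
(See \cite{AW} for the study of resolvents at a random energy.) In the next
three facts, $H',H''$ are real symmetric matrices with resolvents $G',G''$
at $z$. The matrices and the indices may be random, but are independent of
$E$.
\begin{itemize}
\item[(a)] Every entry $G'_{uv}$ is tame. This follows from \eqref{weak}.
\item[(b)] Suppose that, given $H'$ and $v$, the index $u$ takes each value
with probability at most $C/N$. Then $G'_{vu}$ is small. Indeed
$\sum_u|G'_{vu}|^2=\Im G'_{vv}/\eta$ and $\int\Im G'_{vv}\,dE=\pi$.
\item[(c)] Suppose that $H''-H'$ has bounded entries and is supported on
$S\times S$, where $|S|\le C$, and that $G'_{vu}$ is small for all
$u\in S$. Then $G''_{vv'}-G'_{vv'}$ is small for any $v'$. This follows
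from (a) and the resolvent identity.
\end{itemize}

Let $G$ be the resolvent of $\cG=\cG_N$, and $G^h$ the resolvent with the
edge of $h$ deleted. Put $g_h=G^h_{v_hv_h}$.
\begin{itemize}
\item[(d)] If $h$ is uniform of type $\tau$, then $G^h_{v_hv_{\bar h}}$ is
small.
\end{itemize}
To see this, take an independent $h'$ of the same type and delete both
edges. By (b) and (c), the quantities
$G^{hh'}_{v_hv_{\bar h}}-G^h_{v_hv_{\bar h}}$ and
$G^{hh'}_{v_hv_{\bar h'}}$ are small. When the two edges are distinct,
exchanging the partners of $h$ and $h'$ preserves both the law and
$G^{hh'}$. Hence $G^{hh'}_{v_hv_{\bar h}}$ is small too.

We measure $g_h$ in the hyperbolic geometry of the half-plane, as is done
for random operators on trees in \cite{FHS}. For $h$ of type $\tau$ put
\[
w_h=\frac{g_h-\gamma_\tau(z)}{g_h-\overline{\gamma_\tau(z)}} .
\]
This lies in the unit disc and is a Lipschitz function of $g_h$. Let
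$\mu_\tau$ be the empirical law of the $w_h$ of type $\tau$, and let
$\delta(z)=\max_\tau(\int|w|^2d\mu_\tau)^{1/2}$.

Delete from $\cT$ the edge of a half-edge $h$ of type $\tau$, and let $U$
be the first $L$ generations of the tree rooted at $v_h$. Let
$u_1,\dots,u_q$ be the half-edges that lead to the next generation, and let
$\tau_1,\dots,\tau_q$ be the types of their partners. Let
$\Gamma(g_1,\dots,g_q)$ be the root entry of
\begin{equation}\label{Gamma}
\Big(H_U-z-\sum_ig_i\mathbf 1_{v_{u_i}}\mathbf 1_{v_{u_i}}^T\Big)^{-1}.
\end{equation}
Then $\Gamma(\gamma_{\tau_1},\dots,\gamma_{\tau_q})=\gamma_\tau$. In the
coordinates $w$, the function $\Gamma$ becomes a holomorphic map $\Phi$
from the polydisc to the disc, with $\Phi(0)=0$.

\begin{lemma}\label{rde}
For fixed $L$ and a fixed Lipschitz function $\phi$ on the disc,
\[
X=\int\phi\,d\mu_\tau-\int\phi\circ\Phi\;d\mu_{\tau_1}\cdots d\mu_{\tau_q}
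\]
is small.
\end{lemma}

\begin{proof}
We use the local resampling of Bauerschmidt, Huang and Yau \cite{BHY}.
Choose independent uniform half-edges $h,h_1,\dots,h_q$ of types
$\tau,\tau_1,\dots,\tau_q$. Outside an event of probability $O(1/N)$, their
balls of radius $L+2$ are disjoint trees, and we identify $U$ with its copy
at $v_h$. Form $\cG'$ by replacing the pairs
$\{u_i,\bar u_i\},\{h_i,\bar h_i\}$ with
$\{u_i,h_i\},\{\bar u_i,\bar h_i\}$.

Given $U$ and the edge of $h$, the rest of the matching is uniform. We have
relabelled it by the transpositions $(u_i\ \bar h_i)$, and the $\bar h_i$
are uniform and independent of $(\cG,h)$. So the laws of $(\cG',h)$ and
$(\cG,h)$ differ by $O(1/N)$ in total variation.

Let $\hat G$ be the resolvent of $\cG'$ with the edges of
$h,u_1,\dots,u_q$ deleted. Compare it with $G^{h_i}$ by (c), taking
$v=v_{h_i}$. The set $S$ consists of $v_{\bar h_i}$, to which (d) applies,
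and of vertices near $h$ or near $h_j$, $j\ne i$, to which (b) applies.
Hence the matrix $(\hat G_{v_{h_i}v_{h_j}})$ differs from $\diag(g_{h_i})$
by a small amount.

By Schur's formula, $g_h(\cG')$ is the root entry of \eqref{Gamma} with the
first of these matrices in place of $\diag(g_i)$. That inverse has tame
entries by (a). So does \eqref{Gamma} with $g_i=g_{h_i}$, because it is a
block of the resolvent of another graph: attach to $U$, for each $i$, a
separate copy of $\cG$ with the edge of $h_i$ deleted. By the resolvent
identity,
\[
g_h(\cG')-\Gamma(g_{h_1},\dots,g_{h_q})\quad\text{is small.}
\]

For a further independent uniform half-edge $h'$, the difference
$g_{h'}(\cG')-g_{h'}(\cG)$ is small by (b) and (c). By the argument just
given, so is the change in $\Gamma$ evaluated at $q$ such half-edges.
Averaging over them, $X(\cG')-X(\cG)$ is small. Now
\[
\E|X|^2=\E\big[\overline X\phi(w_h)\big]
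-\E\big[\overline X\phi(\Phi(w_{h_1},\dots,w_{h_q}))\big].
\]
Evaluate the first term on $\cG'$ instead of $\cG$. It then differs from
the second by $O((N\eta)^{-c})$.
\end{proof}

\begin{lemma}\label{stab}
There are a constant $C_0$ and a small random variable
$\varepsilon(z)\ge0$ such that
$\delta\le C_0\delta^2+C_0\sqrt\varepsilon$.
\end{lemma}

\begin{proof}
Let $\varphi_i$ be the restriction of $\Phi$ to the $i$th axis. We have
\begin{equation}\label{schwarz}
|\Phi(w)-\Phi'(0)w|\le2\max_i|w_i|^2,\qquad
\Big|\Phi(w)-\sum_i\varphi_i(w_i)\Big|\le C_q\sum_{i<j}|w_iw_j| .
\end{equation}
The first bound is the Schwarz lemma on a line through $0$. For the second,
write $\Phi=\sum_S\Phi_S$ by inclusion--exclusion, where $\Phi_S$ depends
only on the variables in $S$ and vanishes when any of them does. Then
$|\Phi_S|\le2^{|S|}$, and the Schwarz lemma gives
$|\Phi_S|\le2^{|S|}\prod_{i\in S}|w_i|$.

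For $L=1$ we have
$\partial_i\Phi(0)=\gamma_\tau^2\Im\gamma_{\tau_i}/\Im\gamma_\tau$. Call
the moduli of these numbers the weights at the vertex. They are bounded
below, and their sum is at most $1$ by \eqref{imrec}. So at a branch vertex
each weight is at most $1-c$.

We claim that for some fixed large $L$,
\begin{equation}\label{contract}
|\varphi_i(w)|\le c_i|w|,\qquad \sum_ic_i^2\le\tfrac14 .
\end{equation}
The map $\varphi_i$ is a composition of $L$ M\"obius self-maps of the disc
fixing $0$, one for each vertex on the path from $v_{u_i}$ to the root.
Consider them in the half-plane, at $\eta=0$. The map at a branch vertex
sends $\infty$ to $0$, and the rest of the closed half-plane into the open
half-plane. The maps along the interior of a chain send $0$ to a diagonal
Green function of that interior, which is finite by (R3). So after two
branch vertices the closed disc has been mapped into the open disc. By
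compactness, decreasing $\eta_0$ if necessary, the first $L_0$ maps send
the disc into $\{|w|\le\vartheta\}$ with a fixed $\vartheta<1$.

The remaining maps compose to $a_iw/(1-b_iw)$. Here $|b_i|\le1$, and
$|a_i|$ is the product of the weights along the rest of the path. So we may
take $c_i=|a_i|/(1-\vartheta)$. We have $\sum_i|a_i|\le(\max d_a)^{L_0}$,
while $\max_i|a_i|\to0$ uniformly as $L\to\infty$. This proves
\eqref{contract}.

Let $\varepsilon$ be the largest $|X|$ in Lemma \ref{rde}, over all $\tau$
and over two choices: depth $1$ with $\phi(w)=w$, and depth $L$ with
$\phi(w)=|w|^2$. By the first choice and \eqref{schwarz}, the vector of
means $\int w\,d\mu_\tau$ is fixed, up to $O(\delta^2+\varepsilon)$, by the
matrix $\gamma_\tau^2B_{\tau\tau'}\Im\gamma_{\tau'}/\Im\gamma_\tau$. By
(R2), all the means are $O(\delta^2+\varepsilon)$. By \eqref{schwarz}, so
are the integrals $\int\varphi_i\,d\mu_{\tau_i}$. Under the product measure
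the variance of $\sum\varphi_i(w_i)$ is at most $\delta^2/4$, by
\eqref{contract}. Hence
$\|\Phi\|_{L^2}\le\delta/2+C(\delta^2+\varepsilon)$. The second choice now
gives $\delta\le\delta/2+C(\delta^2+\varepsilon)+\sqrt\varepsilon$. Since
$\varepsilon\le2$, the lemma follows.
\end{proof}

\begin{proposition}\label{local}
The variable $\delta(z)$ is small. Moreover, for $z=E+iK/N$ the following
hold as $N\to\infty$ and then $K\to\infty$.
\begin{itemize}
\item[(i)] For independent uniform $h_1,h_2$ of type $\tau$, the
restriction of $G$ to $(v_{h_1},v_{h_2},v_{\bar h_1},v_{\bar h_2})$ tends
to $\bg_\tau(E)\otimes\Id_2$ in probability.
\item[(ii)] $\E\frac1N\sum_v|\Im G_{vv}-\Im m_{a(v)}(E)|\to0$, where $a(v)$
is the class of $v$.
\item[(iii)] $\frac1N\tr G\to m(E)$ in probability.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\delta_0=1/(2C_0)$. By Lemma \ref{stab}, $\delta\le\delta_0$ implies
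$\delta\le2C_0\sqrt\varepsilon$. The number $|w_h|$ is the
pseudo-hyperbolic distance from $g_h(z)$ to $\gamma_\tau(z)$. So the
Schwarz--Pick lemma gives
\[
|\delta(E+i\eta)-\delta(E+i\eta')|\le|\log(\eta/\eta')| .
\]
Consider the heights $\eta e^{j\delta_0/2}$, $j\ge0$, that do not exceed
$\eta_0$. Summing a geometric series, we find that
$2C_0\sqrt\varepsilon\le\delta_0/2$ at all of them, outside an event of
probability $O((N\eta)^{-c})$. Also $\delta(E+i\eta_0)\le\delta_0/2$
outside an event of probability $O(1/N)$, because $\cG$ is locally a tree.
Descending through the heights gives
$\delta(z)\le2C_0\sqrt{\varepsilon(z)}$. So $\delta(z)$ is small.

Together with (b), (c) and (d), this shows that $G^{h_1h_2}$ on the four
vertices tends to $\diag(\gamma_\tau,\gamma_{\bar\tau})\otimes\Id_2$.
Restoring the two edges and using \eqref{edge} gives (i).

For uniform $v$, the nonnegative variable $\Im G_{vv}$ tends to
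$\Im m_{a(v)}(E)$ in probability, by (i). Its mean converges as well, since
the eigenvalue distribution tends to $\nu$ and $E$ is averaged over $J$.
Scheff\'e's lemma gives (ii).

The function $f(x)=\frac1N\tr G(x+i\eta)-m(x+i\eta)$ is the boundary value
of the Stieltjes transform of $\theta=\pi^{-1}\Im f(x)\,dx$. Take a compact
interval $J'$ of regular energies with $J$ in its interior. By (ii) for
$J'$, the total variation of $\theta$ on $J'$ tends to $0$, and
\eqref{weak} controls this part. The measure $\theta$ is a difference of
two probability measures that both tend weakly to $\nu$. So its part
outside $J'$ contributes $o(1)$ on $J$. This proves (iii).
\end{proof}

\section{Eigenvectors}\label{sec:vec}

Let $\psi$ be an $\R^n$-valued function on the vertices. Let $P^\psi_a$ be
the law of its values on the star of a uniform vertex of class $a$, with
half-edges of equal type taken in random order. The edge marginals
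$P^\psi_\tau$ and $P^\psi_{\bar\tau}$ differ by exchanging the two ends.

The next proposition is proved by the entropy and heat flow method of
Backhausz and Szegedy \cite{BS}, who treated regular graphs. Dembo and
McKenzie \cite{DM} extended their theorem to trees of finite cone type, for
processes whose covariance is given by the Green function. We need a
vector-valued statement with no hypothesis on the covariance. The noise
added in Step 1 is also used in \cite{HHW}.

\begin{proposition}\label{gauss}
Let $E$ be a fixed regular energy, and let $P=(P_a)$ be probability laws
carried by $\{r=0\}$. Suppose that for every weak neighborhood $O$ of $P$,
\[
\limsup_N\Pr\big(\text{there is }\psi\text{ with }\|\psi\|^2\le nN
\text{ and }P^\psi\in O\big)>0 .
\]
Then there is an $n\times n$ matrix $S$ such that each $P_\tau$ is centered
Gaussian with covariance $\Im\bg_\tau(E)\otimes S$.
\end{proposition}

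\begin{proof}
Let $X$ have law $P$. It has finite second moments. Let $Z$ now consist of
$n$ independent Gaussian waves, independent of $X$.

\emph{Step 1: $\Psi(X+\sqrt tZ)\ge\Psi(Z)$ for all $t>0$.}
Along a subsequence there are events of probability at least $1/\log N$ on
which we can choose $\psi$, as a function of $\cG$, with $P^\psi\to P$
uniformly. Condition on these events. The graphs still converge locally to
$\cT$. Fix $z=E+i\eta$. Let $Y$ be obtained by adding to each component of
$\psi$ an independent centered Gaussian vector with covariance $t\Im G(z)$.
The eigenvalues of $\Im G$ are $\eta/|\lambda_j-z|^2$, so
\begin{equation}\label{cond}
\Ent(Y\mid\cG)=nN\big(\tfrac12\log(2\pi et\eta)+\cL(z)+o(1)\big).
\end{equation}
By local convergence and the Gaussian Poincar\'e inequality, $P^Y$
converges in probability to the law $Q$ of $X+\sqrt tZ^\eta$, where
$Z^\eta_a$ is Gaussian with covariance $\Im\bg_a(z)\otimes\Id_n$. Each
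$Q_a$ has a density in all $d+1$ coordinates. Let $Q_a^0$ be its marginal
at the center. Entropy is subadditive and concave, and it is upper
semicontinuous when second moments are bounded. Hence
\begin{equation}\label{total}
\Ent(Y)\le N\sum_ap_a\Ent(Q_a^0)+o(N).
\end{equation}

We claim that the mutual information $\Ent(Y)-\Ent(Y\mid\cG)$ is at least
$N\mathcal I(Q)-o(N)$, where
\[
\mathcal I(Q)=\sum_ap_a\big(\Ent(Q^0_a)-\Ent(Q_a)\big)
+\frac12\sum_\tau p_\tau\Ent(Q_\tau).
\]
Partition $\R^n$ into finitely many boxes, regarded as colors. Fix a
coloring of the vertices, and let $Q'$ be a family of laws of colored
stars. We bound the probability that the unconditioned graph produces the
star laws $Q'$, using Shannon entropies. First prescribe for each half-edge
the color at its other end. The number of prescriptions consistent with
$Q'$ is at most
\[
\exp\Big(N\sum_ap_a\big(\Ent(Q'_a)-\Ent(Q_a^{\prime\,0})\big)
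+O(\log N)\Big).
\]
Suppose that $n_{bb'}$ half-edges of type $\tau$ are to go from color $b$
to color $b'$. For $\tau\ne\bar\tau$, the matching respects this with
probability at most $\prod n_{bb'}!/(p_\tau N)!$. For $\tau=\bar\tau$ the
bound is $\prod_{b<b'}n_{bb'}!\prod_b(n_{bb}-1)!!/(p_\tau N-1)!!$. By
Stirling's formula, the product over the pairs $\{\tau,\bar\tau\}$ is
$\exp(-\frac N2\sum p_\tau\Ent(Q'_\tau)+O(\log N))$. So the probability in
question is at most $\exp(-N\mathcal I(Q')+O(\log N))$.

Let $[Q]$ be the discretization of $Q$. Under the joint law of $(Y,\cG)$,
the colored star laws are within $o(1)$ of $[Q]$ with probability tending
to $1$. There are polynomially many $Q'$, and the conditioning costs at
most a factor $\log N$. So under the product of the marginals the same
event has probability at most $\exp(-N\mathcal I([Q])+o(N))$. By data
processing, the mutual information is at least $N\mathcal I([Q])-o(N)$.
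Finally, $p_\tau=p_{\bar\tau}$ gives
\[
\mathcal I(Q)=\sum_ap_a\mathrm{KL}(Q_a)
-\frac12\sum_\tau p_\tau\mathrm{KL}(Q_\tau),
\]
and likewise for $[Q]$. Here $\mathrm{KL}$ is relative entropy with respect
to the product of the one-vertex marginals. These relative entropies are
finite and converge under refinement of the partition. This proves the
claim.

Combining the claim with \eqref{cond} and \eqref{total},
\[
\tfrac n2\log(2\pi et\eta)+n\cL(z)\le
\sum_ap_a\Ent(Q_a)-\frac12\sum_\tau p_\tau\Ent(Q_\tau).
\]
On a star use the coordinates $(\xi_0,\dots,\xi_{d-1},r)$, which preserve
volume. We have $r(X)=0$. Each component of $r(Z^\eta)$ has variance
$\int\eta(x-E)^2|x-z|^{-2}d\nu_a\le\eta$. So $\Ent(Q_a)$ is at most
$\frac n2\log(2\pi et\eta)$ plus the entropy of the first $d$ coordinates,
and the terms containing $\log\eta$ cancel. Let $\eta\to0$. The entropy of
$X$ plus a nondegenerate Gaussian is continuous in the covariance of the
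latter. We obtain $\Psi(X+\sqrt tZ)\ge n\cL(E+i0)$, which is $\Psi(Z)$ by
Lemma \ref{wave}.

\emph{Step 2: monotonicity.}
Now write $Y=X+\sqrt tZ$, and put $\hat Z_a=\E[Z_a\mid Y_a]$ and
$\hat Z_\tau=\E[Z_\tau\mid Y_\tau]$. On a star or an edge, take the inverse
covariance form of $Z$ as the metric. The gradient of the log-density of
$Y$ is then $-\hat Z/\sqrt t$, and de Bruijn's identity reads
$\frac d{dt}\Ent(Y)=\E\|\hat Z\|^2/2t$. By Lemma \ref{wave} and the
symmetry between $\tau$ and $\bar\tau$,
\begin{align*}
2t\frac d{dt}\Psi(Y)
&=\sum_ap_a\sum_i\E\big|\ell_{\tau_i}(\hat Z_{a,0},\hat Z_{a,i})\big|^2
-\sum_\tau p_\tau\E\big|\ell_\tau(\hat Z_\tau)\big|^2\\
&=\sum_ap_a\sum_i\E\big|\ell_{\tau_i}
\big((\hat Z_{a,0},\hat Z_{a,i})-\hat Z_{\tau_i}\big)\big|^2\ \ge0 .
\end{align*}
The second equality holds because $\hat Z_{\tau_i}$ is the conditional
expectation of $(\hat Z_{a,0},\hat Z_{a,i})$ given the values of $Y$ on the
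$i$th edge.

As $t\to\infty$, $\Psi(Y)=\Psi(Z+X/\sqrt t)\to\Psi(Z)$. By Step 1, the
nondecreasing function $\Psi(Y)$ is therefore constant. The form
$\ell_\tau$ is injective on real vectors, since $\gamma_{\bar\tau}$ is not
real. Hence
\begin{equation}\label{equal}
(\hat Z_{a,0},\hat Z_{a,i})=\hat Z_{\tau_i}\qquad\text{for all }a,i.
\end{equation}

\emph{Step 3: the case of equality.}
Take $t=1$. Both sides of \eqref{equal} are smooth functions of $Y_a$,
whose density on $\{r=0\}$ is positive. So they agree everywhere on
$\{r=0\}$. Let $\xi:\cT\to\R^n$ be any solution of $H\xi=E\xi$, and apply
these functions to $\xi$ on every star and edge. By \eqref{equal} the
results fit together into one function $\hat\xi$. It is again a solution,
since $r(\hat Z_a)=0$. As $\cT$ has no leaves, every local solution extends
to a global one.

At a branch vertex $v$, the values of $\xi$ at $v$ and at two of its
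neighbors can be chosen freely, and $\hat\xi(v)$ can be computed from
either edge. So $\hat\xi(v)=f_v(\xi(v))$ for a smooth function $f_v$. By
\eqref{chain},
\[
\sum_{i=0}^d\alpha_if_{v_i}(\xi_i)=0\qquad\text{whenever}\qquad
\sum_{i=0}^d\alpha_i\xi_i=0 .
\]
Differentiating along the constraint and using (R4), we get
$f'_{v_i}(\xi_i)=f'_{v_j}(\xi_j)$ for $i\ne j$ and arbitrary $\xi_i,\xi_j$.
So all the $f_v$ are affine, with a common linear part $\kappa$. The
solution $\hat\xi-\kappa\xi$ does not depend on $\xi$ at the branch
vertices. By (R3) it does not depend on $\xi$ anywhere.

The Euclidean gradient of the log-density of $Y_\tau$ is therefore affine,
with linear part $-(\Im\bg_\tau)^{-1}\otimes\kappa$. So $Y_\tau$ is
Gaussian with covariance $\Im\bg_\tau\otimes\kappa^{-1}$. Dividing
characteristic functions, $X_\tau$ is Gaussian with covariance
$\Im\bg_\tau\otimes(\kappa^{-1}-\Id)$. The mean of $X$ is a solution that
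depends only on the class, so it vanishes by (R3).
\end{proof}

Let $E$ again be uniform on $J$. For each graph fix an orthogonal real
eigenbasis with $\|\psi_j\|^2=N$. Until the end of the proof of Theorem
\ref{sine}, we put $x_j=N(\lambda_j-E)$ and number the eigenvalues so that
$|x_1|\le|x_2|\le\cdots$. Suppose that weights $c_j\ge0$ are attached to
the eigenvectors independently of $E$. Integrating over $E$ gives, for
$\phi\ge0$,
\begin{equation}\label{avg}
\E\sum_jc_j\phi(x_j)\le\frac1{|J|}\int\phi(x)\,dx\cdot\E\frac1N\sum_jc_j .
\end{equation}

\begin{proposition}\label{vectors}
For fixed $n$, the variable $x_n$ is tight. For
$\psi=(\psi_1,\dots,\psi_n)$, the law $P^\psi_\tau$ converges in
probability to the centered Gaussian law with covariance
$\Sigma\otimes\Id_n$, where $\Sigma=\Im\bg_\tau(E)/\Im m(E)$.
\end{proposition}

\begin{proof}
If $|x_n|>T$, then
\[
\frac1N\Im\tr G(E+iK/N)\le\frac nK+K\sum_{|x_j|>T}x_j^{-2}.
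\]
The last sum has mean $O(1/T)$ by \eqref{avg}. Take $K$ large and then $T$
large. Proposition \ref{local}(iii) gives tightness.

Next we show that no variance is lost in the limit. Put
$c_j=\frac1N\sum_v\psi_j(v)^21_{\{\psi_j(v)^2>M\}}$. We have
$\Im G_{vv}(E+iK/N)\ge\frac1{2K}\sum_{|x_j|\le K}\psi_j(v)^2$. So for
$M\ge4K\max_a\Im m_a(E)$,
\[
\frac1{2K}\sum_{|x_j|\le K}c_j\le
\frac2N\sum_v|\Im G_{vv}-\Im m_{a(v)}(E)| .
\]
Integrate this over a slightly larger interval of regular energies and
apply Proposition \ref{local}(ii). For some neighborhood $J'$ of $J$, we
find that $\E\frac1N\sum_{\lambda_j\in J'}c_j\to0$ as $N\to\infty$ and then
$M\to\infty$. By \eqref{avg} and tightness, $c_1+\dots+c_n\to0$ in
probability in the same limit.

Let $(E,P)$ be a subsequential limit in law of $(E,P^\psi)$. Since
$\|(H-E)\psi\|^2/N\to0$ in probability, $P$ is almost surely carried by
$\{r=0\}$. Almost surely $P$ also lies in the support of its own law, so
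Proposition \ref{gauss} applies to it. By the previous paragraph, the
identity $\frac1N\sum_v\psi(v)\psi(v)^T=\Id_n$ passes to the limit. It
gives $\Im m(E)\,S=\Id_n$.
\end{proof}

\section{Level spacings}\label{sec:spacings}

\begin{proof}[Proof of Theorem \ref{sine}]
Steps 2 and 3 adapt the switching argument of \cite{HHW} to an edge whose
two ends need not be alike.

\emph{Step 1: the limiting resolvent.}
Fix a type $\tau$, write $\bg=\bg_\tau(E)$, and choose $h_1,h_2$ as in
Proposition \ref{local}(i). Let $u_j\in\R^2\otimes\R^2$ be the restriction
of $\psi_j$ to the four vertices listed there. The normalized trace of
$G(E+\zeta/N)$ and its restriction to those vertices are
\[
s_N(\zeta)=\sum_j\frac1{x_j-\zeta},\qquad
R_N(\zeta)=\sum_j\frac{u_ju_j^T}{x_j-\zeta}.
\]
These functions have nonnegative imaginary part, and their values at $i$
are tight by \eqref{weak}. So they are tight for locally uniform
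convergence on the upper half-plane. Pass to a subsequence along which
$(E,s_N,R_N,(x_j),(u_j))$ converges in law, and call the limit
$(E,s,R,(x_j),(u_j))$.

The function $s$ is particle-generated, with poles $x_j$. By Proposition
\ref{local}(iii), $s(iK)\to m(E)$ in probability, so $c=0$ in \eqref{nev}.
By Proposition \ref{vectors}, given $E$, $s$ and $(x_j)$, the $u_j$ are
independent centered Gaussians with covariance $\Sigma\otimes\Id_2$. We
claim that
\begin{equation}\label{limit}
R=\br\otimes\Id_2+D,\qquad
D(\zeta)=\sum_j\frac{u_ju_j^T-\Sigma\otimes\Id_2}{x_j-\zeta},
\end{equation}
where $\br=\Re\bg+(s-\Re m(E))\Sigma$. The series converges in $L^2$ of the
conditional law.

To prove this, define $D_N$ from $s_N$ and $R_N$ by the first formula in
\eqref{limit}. For every $K$,
\[
D_N(\zeta)=\Re D_N(iK)+\sum_j(u_ju_j^T-\Sigma\otimes\Id_2)
\Big(\frac1{x_j-\zeta}-\frac{x_j}{x_j^2+K^2}\Big).
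\]
The first term tends to $0$ as $N\to\infty$ and then $K\to\infty$, by
Proposition \ref{local}(i),(iii). In the sum, the terms with $|x_j|>T$ have
total mean size $O_{K,\zeta}(1/T)$, by \eqref{avg} and
$\sum_j|u_j|^2=4N$. So for fixed $K$ the sum converges to the same
expression in the limiting variables. As $K\to\infty$ that expression tends
to $D(\zeta)$, because $\sum x_j^2/(x_j^2+K^2)^2\to0$. This proves
\eqref{limit}. In particular $\Im R$ is almost surely positive definite.

\emph{Step 2: symmetries.}
Let $\mathsf A=\left(\begin{smallmatrix}0&\Id_2\\ \Id_2&0
\end{smallmatrix}\right)$ be the adjacency matrix of the two edges. The
group of block diagonal matrices $O\in O(2)\times O(2)$ acts continuously
on the pairs $(s,R)$ with $\Im R>0$, by
\[
\tilde R^{-1}-\mathsf A=O(R^{-1}-\mathsf A)O^T,\qquad
\tilde s-\partial_\zeta\log\det\tilde R=s-\partial_\zeta\log\det R .
\]
For $O=\diag(O_1,O_1)$ this fixes $s$ and conjugates $R$ by $O$. By
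\eqref{limit} it preserves the law of $(E,s,R)$.

Now let $O=\diag(\Id_2,\Pi)$, where $\Pi$ exchanges the two coordinates.
Exchanging the partners of $h_1$ and $h_2$ adds
$\Delta=O^T\mathsf AO-\mathsf A$ to $H$ on the four vertices, and swaps the
last two of them. It replaces $R_N^{-1}$ by $O(R_N^{-1}+\Delta)O^T$, and
multiplies $\det(H-z)$ by
$\det(\Id+\Delta R_N)=\det R_N/\det\tilde R_N$. So it realizes the action
of $O$ on $(s_N,R_N)$. The exchange preserves the law of the graph on the
event that the four vertices are distinct. Hence this $O$ also preserves
the law of $(E,s,R)$.

All reflections of the plane are conjugate to $\Pi$, and they generate
$O(2)$. So the law is invariant under the whole group.

\emph{Step 3: the loop equations.}
Condition on $E$. Multiply $\zeta$ and the $x_j$ by $\Im m(E)$, multiply
the $u_j$ by $\sqrt{\Im m(E)}$, and replace $s$ by
$(s-\Re m(E))/\Im m(E)$. The action and \eqref{limit} keep their form, now
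with $\Sigma=\Im\bg$ and $\br=\Re\bg+s\Sigma$.

Let $\omega=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$,
$\Omega=\diag(0,\omega)$ and $\Lambda=\omega\otimes\omega$. Then
$[\mathsf A,\Omega]=\Lambda$ and $[\Lambda,\Omega]=-\mathsf A$. Put
$y=\tr\Lambda R=\tr\Lambda D$. Along the periodic flow
$O=e^{\theta\Omega}$ we have
\[
\dot R=[\Omega,R]-R\Lambda R,\qquad \dot s=-y',\qquad
\dot y=-\tr\mathsf AR-\tr(\Lambda R\Lambda R).
\]

We average over the $u_j$. For a symmetric $2\times2$ matrix $\mathbf b$,
the square of $\Lambda(\mathbf b\otimes\Id_2)$ has trace $4\det\mathbf b$.
So $u_j^T\Lambda u_j$ has mean $0$ and variance $8\det\Sigma$. Therefore
\begin{align*}
\E[y(\zeta)y(\zeta_1)\mid s]
&=8\det\Sigma\;\frac{s(\zeta)-s(\zeta_1)}{\zeta-\zeta_1},\\
\E[\tr(\Lambda D\Lambda D)\mid s]&=(8-4)\det\Sigma\;s',\\
\E[\dot y\mid s]&=-4(\br_{12}+\det\br)-4\det\Sigma\;s' .
\end{align*}
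The quantity $\br_{12}+\det\br$ is a real quadratic polynomial in $s$, with
leading coefficient $\det\Sigma>0$. At $s=i$ it equals
$\bg_{12}+\det\bg$, which is $0$ by \eqref{edge}. So it is
$\det\Sigma\,(s^2+1)$.

Let $f$ be an entire function of $s(\zeta_1),\dots,s(\zeta_p)$. The
derivative of $y(\zeta)f$ along the flow integrates to zero over a period.
If this derivative is integrable, then its mean is zero, by invariance and
Fubini's theorem. Dividing by $-4\det\Sigma$ gives exactly \eqref{loop}.

It remains to check integrability. Since
$\sum|x_j-\zeta|^{-2}=\Im s(\zeta)/\Im\zeta$, the conditional means of
$|\dot y(\zeta)|$ and $|y(\zeta)y'(\zeta_j)|$ are bounded by polynomials in
$|s(\zeta)|$ and $|s(\zeta_j)|$. So \eqref{loop} holds with
$\zeta_1=\zeta$, $\zeta_2=\bar\zeta$ and
$f=\bar s^2|s|^{2q}e^{-\epsilon|s|^2}$, where $s=s(\zeta)$, $q\ge0$ is an
integer and $\epsilon>0$. In this case $s'$ and the differentiated
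quotients in \eqref{loop} are $O_\zeta(|s|)$. Hence
\[
\E\big[|s|^{2q+4}e^{-\epsilon|s|^2}\big]\le C_{q,\zeta}\,
\E\big[(1+|s|^{2q+3}+\epsilon|s|^{2q+4})e^{-\epsilon|s|^2}\big].
\]
For small $\epsilon$ this bounds the left side uniformly in $\epsilon$.
Thus all moments of $s(\zeta)$ are finite, and \eqref{loop} holds for every
polynomial $f$.

By Theorem \ref{BH}, for almost every $E$ the limit of
$\{N\Im m(E)(\lambda_j-E)/\pi\}$ is $\Sine$. Since $\rho=\Im m/\pi$ and the
subsequence was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Number the eigenvalues increasingly again. The unfolding map sends $I$ onto
an interval $\hat I$ of length $N\nu(I)$. Let $E$ have law
$\nu|_I/\nu(I)$, so that its image $y$ is uniform on $\hat I$. Up to
arbitrarily small $\nu$-measure, $I$ is a finite disjoint union of compact
intervals of regular energies. Near each of them $\rho$ is smooth and
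positive. So Theorem \ref{sine} shows that the configuration
$\Xi_y=\{\hat\lambda_j-y\}$ converges in law to $\Sine$.

Fix $\sigma>0$. For a configuration $\Xi$, let $Kf_K(\Xi)$ be the number of
its points in $[0,K)$ whose successor is within distance $\sigma$. The
function $f_K$ is continuous at almost every realization of $\Sine$. By the
ergodic theorem, $f_K(\Sine)\to\FG(\sigma)$ almost surely. Therefore
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\
\E\frac1{|\hat I|}\int_{\hat I}\big(\FG(\sigma)-f_K(\Xi_y)\big)_+\,dy=0 .
\]
Integrate $f_K(\Xi_y)$ over those $y$ for which $[y,y+K+\sigma]$ lies in
the interior of $\hat I$. This counts only spacings of length at most
$\sigma$ between eigenvalues in $I$, each with weight at most $1$. So with
probability tending to $1$ there are at least
$N\nu(I)(\FG(\sigma)-o(1))$ such spacings.

The same argument, applied to the other points in $[0,K)$, gives at least
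$N\nu(I)(1-\FG(\sigma)-o(1))$ spacings longer than $\sigma$. The total
number of spacings in $I$ is $N\nu(I)(1+o(1))$. Hence
$F_{\cG_N,I}(\sigma)\to\FG(\sigma)$ in probability. Both functions are
monotone and $\FG$ is a continuous distribution function, so the
convergence is uniform in $\sigma$.
\end{proof}

\subsection*{Conclusion}
For every pattern satisfying \eqref{deg}, almost all large graphs have GOE
spacings in the continuous spectrum. This contains the conjecture of
\cite{JMRR} and its bipartite counterpart. The condition $\max d_a\ge3$
cannot be dropped. Without it the graph is a union of $o(N)$ cycles with
periodic potential, and all but boundedly many eigenvalues of each cycle
are double. Unlike \cite{OA,HHW}, our method says nothing at a single fixed
energy. It also gives no rate of convergence, so it does not reach the
limit law for $\sqrt N\,\Disc$ suggested by the experiments in \cite{JMRR}.

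\end{document}
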